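\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\cset}{\mathcal C}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\dam}{\mathsf{dam}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\APSP}{\textsf{APSP}\xspace}
\newcommand{\dquery}{\textsf{dist-query}\xspace}
\newcommand{\proccut}{\textsf{ProcCut}\xspace}
\newcommand{\algrelax}{\textsf{AlgRelax}\xspace}
\newcommand{\algroute}{\textsf{AlgRoute}\xspace}
\newcommand{\home}{\mathsf{CoveringCluster}}

\title{Decremental All-Pairs Shortest Paths with Logarithmic Approximation and Polylogarithmic Update Time}
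\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the decremental All-Pairs Shortest Paths (APSP) problem: an undirected $n$-vertex $m$-edge graph with edge lengths in $[1,L]$ loses its edges one at a time, and we must answer approximate distance queries between arbitrary pairs of vertices. Total update time $m^{1+o(1)}$ is known to be achievable, with approximation $O(\log n)$ against an oblivious adversary [Chechik, FOCS 2018], and with larger approximation factors deterministically [Chuzhoy, STOC 2021; Haeupler, Long and Saranurak, FOCS 2024]. In sparse graphs, all these algorithms spend super-polylogarithmic time per deletion. Making both the approximation factor and the update time polylogarithmic was raised as an open problem by [Forster, Nazari and Probst Gutenberg, STOC 2023], who achieved this for edge insertions.

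Our main result is a randomized algorithm for edge deletions with approximation factor $O(\log n)$, total update time $O(m\cdot\poly\log n\cdot\log(2L))$, and query time $O(\log n\cdot\log\log(nL))$, that works against an \emph{adaptive adversary}. The approximation factor is within $O(\log\log n)$ of the best one known for static distance oracles with near-linear preprocessing time and polylogarithmic query time.

With approximation factor $O(\log^5n)$, we obtain the same time bounds against an adversary who sees the entire memory of the algorithm. This second algorithm maintains Sparse Neighborhood Covers in which each vertex ever belongs to $O(\log^2n)$ clusters, and its only randomized component is the cut player of the static Cut-Matching game.
\end{abstract}

\tableofcontents

\section{Introduction}

In the decremental All-Pairs Shortest Paths (\APSP) problem, the input is an undirected graph $G$ with edge lengths $1\le \ell(e)\le L$, whose edges are deleted online. We denote by $n$ and $m$ the initial numbers of vertices and edges, and assume that $G$ is simple and initially connected, and that $\log L\le\poly(n)$. At any time we may receive a query $\dquery(x,y)$, and must return a value between $\dist_G(x,y)$ and $\alpha\cdot\dist_G(x,y)$. An algorithm is judged by its \emph{approximation factor} $\alpha$, its \emph{query time}, and its \emph{total update time} over the whole deletion sequence. We only discuss algorithms with polylogarithmic query time.

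For a randomized algorithm it also matters how the deletions are chosen. An \emph{oblivious} adversary commits to them in advance. An \emph{adaptive} adversary chooses each deletion after seeing all earlier outputs, which is what happens when the data structure is a subroutine of another algorithm. We call an adversary \emph{fully informed} if it also sees the memory of the algorithm, including all random bits drawn so far.

Against an oblivious adversary, Chechik \cite{Che18} obtained approximation $(2+\eps)k-1$ with total update time $mn^{1/k+o(1)}$, for polynomially bounded lengths. This nearly matches the static oracle of Thorup and Zwick \cite{TZ05}. {\L}\k{a}cki and Nazari \cite{LN22} removed the $n^{o(1)}$ factor for sufficiently dense graphs.

Against an adaptive adversary, Chuzhoy \cite{Chu21} gave a deterministic algorithm with approximation $(\log m)^{2^{O(1/\eps)}}$ and total update time $m^{1+O(\eps)}(\log m)^{O(1/\eps^2)}$; a related result was obtained independently in \cite{BGS21}. She asked whether the approximation can be substantially improved while the update time stays close to linear. Later work gave deterministic algorithms that also support insertions \cite{CZ23,KMP24,HLS24}. The best tradeoff among them, due to Haeupler, Long and Saranurak \cite{HLS24}, is approximation $2^{\poly(1/\eps)}$ with update time $n^{\eps}$, for $\eps\ge 1/\log^{c}n$ and a small constant $c>0$.

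None of these algorithms has polylogarithmic update time in sparse graphs, for any choice of its parameters. Forster, Nazari and Probst Gutenberg \cite{FNP23} drew attention to this $n^{o(1)}$ bottleneck, noted that it persists for oblivious adversaries, and removed it for graphs that undergo only insertions. For deletions, one would like an algorithm that has:
\begin{itemize}
\item total update time $m\cdot\poly\log n$, for all graph densities;
\item an approximation factor close to that of static oracles; and
\item guarantees that hold against an adaptive adversary.
\end{itemize}
We give an algorithm with all three properties. Its approximation factor is $O(\log n)$. For comparison, the static oracle of \cite{TZ05} has approximation $\Theta(\log n/\log\log n)$ when its preprocessing time is $m\cdot\poly\log n$. Constant approximation with $n^{o(1)}$ update and query time is impossible under the 3SUM or the APSP conjecture \cite{ABKZ22}.

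\subsection{Other Related Work}

\paragraph{Single-Source Shortest Paths.}
In undirected graphs, $(1+\eps)$-approximate distances from a fixed source can be maintained in total time $m^{1+o(1)}$, as shown in \cite{HKN18} for an oblivious adversary and in \cite{BGS21} deterministically. Both algorithms run Even--Shiloach trees \cite{ES81} on top of hopsets or emulators. For recent work on directed graphs, see \cite{CLMW26}.

\paragraph{Transshipment.}
In the parallel setting, the overhead of hopsets was eliminated by means of gradient descent for the transshipment problem, following Sherman \cite{She17}. The work closest to ours in technique is the static algorithm of Rozho\v{n} et al.~\cite{RGHZL22}. It uses neighborhood covers at small distance scales to precondition a transshipment computation, which in turn produces a cover at the next scale.

\subsection{Our Results and Techniques}

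\begin{theorem}\label{thm:main}
There is a randomized algorithm for decremental \APSP that supports \dquery with approximation factor $O(\log n)$ and query time $O(\log n\cdot\log\log(nL))$, and has total update time $O(m\cdot\poly\log n\cdot\log(2L))$. With high probability, these guarantees hold for all pairs of vertices at all times, against an adaptive adversary.
\end{theorem}

Most of our work goes into the following theorem, from which we then derive Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:informed}
There is a randomized algorithm for decremental \APSP with approximation factor $O(\log^5n)$ and the time bounds of Theorem~\ref{thm:main}. The time bounds always hold, and the answers are correct with high probability against a fully informed adversary.

With the same guarantees, for any $\Delta>0$, a weak $(\Delta,O(\Delta\log^5n))$-neighborhood cover of $G$ can be maintained in total time $O(m\cdot\poly\log n)$. Clusters only lose vertices, every new cluster is a subset of an existing one, and every vertex ever belongs to $O(\log^2n)$ clusters.
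\end{theorem}

The corresponding bound on the number of clusters per vertex in \cite{Chu21} is $m^{O(1/\log\log m)}$. Unlike the algorithms of \cite{Chu21,HLS24}, ours are Monte Carlo and return distance estimates only, not paths. The exponent of the logarithm in the update time is a large constant that we have not tried to optimize.

\paragraph{Covers at all distance scales.}
We use the outer framework of \cite{Chu21}. For every scale $D=2^i$ we maintain a neighborhood cover, and when we find a vertex whose ball is small compared to its cluster, we cut a ball around it out of the cluster. The task is then to certify, at all times, that every cluster has diameter at most $\alpha D$. Earlier algorithms use the clusters of smaller scales as shortcuts. The error of these shortcuts is inherited by the next scale, so only a few levels of recursion are affordable, and each level is expensive. In our algorithm, the error $\alpha$ of the smaller scales affects only the \emph{running time} at scale $D$, and not the diameter bound. The same $\alpha$ therefore works for all scales.

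\paragraph{Local relaxation.}
The smaller covers provide a family of functions, called bumps, such that every Lipschitz function is a combination of bumps with polylogarithmic coefficients. This is a dynamic and dual form of the oblivious routing of \cite{RGHZL22}. For each cluster we define a convex potential, similar to the soft-max potentials of \cite{She17}, and take a step along a bump whenever its directional derivative is large. The time of each step is charged to the decrease in the potential, in the spirit of the local energy-decreasing updates of \cite{KOSZ13}. Deletions never increase the potential. When no step is available, \emph{every} Lipschitz function satisfies an inequality that involves only its own support. Applying it to truncated distance functions gives guarantees for individual vertices.

\paragraph{Expanders with slowly growing edge masses.}
As in \cite{Chu21,BGS21}, we embed an expander into each cluster. We keep a non-decreasing mass on every edge, that bounds its length times its congestion. This is a version of congestion balancing \cite{BGS20,BGS21}, which we implement using only static transshipment computations. The key observation is that a damaged part of an embedding path can be bypassed at a cost proportional to its length, as long as its two ends have kept their clusters at the smaller scales. Each vertex changes clusters only $\poly\log n$ times, so an embedding is recomputed only $\poly\log n$ times, however many edges its paths contain. In between, local relaxation plays the role of expander pruning \cite{SW19}.

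\paragraph{Hiding the randomness.}
To reach approximation $O(\log n)$, we need to know ball sizes quite accurately. They can be estimated from distances to random vertex sets \cite{Coh97}, but an adaptive adversary could learn these sets from our decisions. We therefore define an ideal process that chooses its cuts by the exponential mechanism \cite{MT07}, using exact ball sizes and size-dependent radii as in \cite{Sey95}. We then simulate it exactly by rejection sampling, with the estimates serving only as proposals. In contrast to the methods based on differential privacy \cite{BKM22}, there is no privacy loss that accumulates over time.

\paragraph{Directions for future improvements.}
A deterministic cut player with near-linear running time and polylogarithmic guarantees would make Theorem~\ref{thm:informed} deterministic, with polylogarithmic approximation. The known ones \cite{CGL20,Chu23} have an $n^{o(1)}$ overhead. It also remains open to report paths, and to reach approximation $O(\log n/\log\log n)$.

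\subsection{Organization}
Section~\ref{sec:prelims} contains preliminaries. In Section~\ref{sec:valid} we state two theorems about neighborhood covers in graphs of bounded degree, and deduce Theorems~\ref{thm:main} and~\ref{thm:informed} from them. Sections~\ref{sec:cut}--\ref{sec:route} develop our tools. The two theorems are proved in Sections~\ref{sec:together} and~\ref{sec:log}.

\section{Preliminaries}\label{sec:prelims}

Logarithms are to base $2$ unless indicated otherwise, and $a^+=\max\{a,0\}$. For a function $\mu$ and a set $A$ we write $\mu(A)=\sum_{x\in A}\mu(x)$. We denote by $B_G(v,r)$ and $B_G(A,r)$ the sets of vertices within distance $r$ of a vertex $v$ and of a set $A$. As is customary for gradient methods, we count operations on real numbers, including $\exp$ and $\log$, at unit cost.

Every edge $e=(u,v)$ has a fixed arbitrary orientation. For a function $g$ on the vertices we let $\nabla_eg=(g(u)-g(v))/\ell(e)$. We call $g$ \emph{Lipschitz} if $|\nabla_eg|\le1$ for every edge of the current graph.

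\paragraph{Neighborhood Covers.}
The \emph{weak diameter} of a vertex set $C$ is $\max_{x,y\in C}\dist_G(x,y)$. A \emph{weak $(D,D')$-neighborhood cover} \cite{AP90} is a family of vertex sets, called clusters, of weak diameter at most $D'$, such that every ball $B_G(v,D)$ is contained in some cluster.

\paragraph{Flows.}
A \emph{demand} is a real function $b$ on the vertices that sums to $0$. A flow $f\in\mathbb R^E$ \emph{routes} $b$ if the net flow leaving each vertex $v$ is $b(v)$. Its \emph{cost} is $\sum_e\ell(e)|f_e|$. We use two static results.

\begin{theorem}[Primal-dual transshipment \cite{RGHZL22}; see also \cite{Zuz23}]\label{thm:trans}
There is a deterministic algorithm that, given a connected $m$-edge graph with integral lengths in $[1,W]$ and a demand $b$, computes in time $O(m\poly\log(mW))$ a flow $f$ routing $b$ and a Lipschitz function $g$, such that the cost of $f$ is at most $2\langle b,g\rangle$.
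\end{theorem}

\begin{theorem}[Flow rounding and decomposition \cite{KP15,ST83}]\label{thm:round}
There is a deterministic algorithm that, given disjoint vertex sets $X,X'$ of equal size in a connected $m$-edge graph, and a flow $f$ routing $\mathbf 1_X-\mathbf 1_{X'}$, computes in time $O(m\log m)$ a perfect matching between $X$ and $X'$ with the following property. There exist paths connecting the matched pairs, such that each edge $e$ lies on at most $\lceil|f_e|\rceil$ of them.
\end{theorem}

\paragraph{The Cut-Matching Game.}
The game \cite{KRV09} is played on a set $K$ of even size. In each round the cut player chooses a bisection of $K$, and the matching player responds with a perfect matching across it.

\begin{theorem}[\cite{OSVV08}]\label{thm:cmg}
There is a constant $c_0\ge 1$ and a randomized cut player that, for $|K|\ge c_0$, plays $q\le c_0\log^2|K|$ rounds in time $O(|K|\poly\log|K|)$. Against every matching player, the following holds with probability at least $1/c_0$: for every $A\subseteq K$ with $|A|\le|K|/2$, at least $q|A|/(c_0\log|K|)$ edges of the $q$ matchings leave $A$.
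\end{theorem}

If this event happens, we call the game \emph{successful}.

\section{Valid Inputs, Cluster Splitting, and the Main Technical Results}\label{sec:valid}

\subsection{Valid Inputs and Splits}

\begin{definition}[Valid Input]
A valid input $(G,W)$ consists of an integer $W$ that exceeds a sufficiently large constant, and a graph $G=(V,E)$ undergoing edge deletions, with $|V|\le W$, maximum degree at most $3$, and integral edge lengths in $[1,W]$. A \emph{scale} is an integral power $D\le W$ of $2$.
\end{definition}

From now on $\tO(\cdot)$ hides $\poly\log W$ factors, and ``with high probability'' means with probability $1-W^{-c}$ for any desired constant $c$. We set
\[\lambda=\lceil\log_{3/2}W\rceil,\qquad \omega=2\lambda^2,\qquad \alpha=\text{the least power of $2$ that is at least }10^6c_0\lambda^5 .\]
Note that $2^\lambda\ge W^{1.7}$, and that there are at most $\lambda$ scales $D\ge1/2$.

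For a scale $D\ge1$ we maintain a family $\cset_D$ of clusters, starting from $\cset_D=\{V\}$. For $C\in\cset_D$, let $H_C$ be the graph with vertex set $C$ that contains all current edges of $G[C]$ of length at most $D$. The family changes only through the following operation.

\begin{definition}[Split]
To split $C\in\cset_D$ at a vertex $z\in C$ with radius $r\ge0$, we add the new cluster $C'=B_{H_C}(z,r+2D)$ to $\cset_D$, and then delete the vertices of $B_{H_C}(z,r)$ from $C$. The vertices of $C'$ are \emph{affected} by the split.
\end{definition}

\begin{observation}\label{obs:cover}
For every vertex $v$ we can maintain a cluster $\home(v)\in\cset_D$ containing $B_G(v,D)$, in time $\tO(|C'|)$ per split.
\end{observation}
\begin{proof}
Deletions only shrink balls. Suppose that $C=\home(v)$ is split. Since $B_G(v,D)\subseteq C$, we have $B_G(v,D)=B_{H_C}(v,D)$. If $\dist_{H_C}(z,v)\le r+D$, this ball lies in $C'$, and we set $\home(v)=C'$. Otherwise it is disjoint from $B_{H_C}(z,r)$, so it remains in $C$.
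\end{proof}

For a scale $D<1$ we let $\cset_D$ consist of all singletons, so the observation holds trivially. A scale $D$ is \emph{valid} at a given time if every cluster of $\cset_D$ has weak diameter at most $\alpha D$.

\subsection{Statement of the Main Technical Results}

\begin{theorem}\label{thm:NC}
There is a randomized algorithm that, given a valid input $(G,W)$, maintains the families $\cset_D$ for all scales $D\ge1$ in total time $\tO(|V|)$. At each scale, every vertex is affected by at most $\omega$ splits. With high probability, against a fully informed adversary, all scales are valid after the initialization and after every update.
\end{theorem}

\begin{theorem}\label{thm:logNC}
There is a randomized algorithm that, given a valid input $(G,W)$ and a scale $D\ge1$, maintains a family $\cset_D$ such that, with high probability, the total update time is $\tO(|V|)$, and after the initialization and after every update each graph $H_C$ has diameter $O(D\log W)$. This holds against an adversary who sees all splits performed on $\cset_D$.
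\end{theorem}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:informed}}

We use a standard transformation. Let $G$ be an $m$-edge graph with non-negative lengths and no isolated vertices, let $\Delta>0$ and $0<\eps\le1$, and let $\delta=\eps\Delta/(2m)$. Replace every vertex $v$ by a path of $\deg(v)$ \emph{copies} of $v$, joined by edges of length $1$, and attach the edges of $v$ to distinct copies. Discard each original edge $e$ with $\ell(e)>\Delta$, and give each remaining one length $\lfloor\ell(e)/\delta\rfloor+1$. The resulting graph $G'$ has $2m$ vertices and maximum degree at most $3$. A simple path in $G'$ has fewer than $2m$ edges, so for any copies $x',y'$ of $x,y$, at all times,
\begin{equation}\label{eq:normalize}
\dist_G(x,y)\le\delta\cdot\dist_{G'}(x',y'),\qquad\text{and}\qquad \delta\cdot\dist_{G'}(x',y')\le\dist_G(x,y)+\eps\Delta\ \text{ if }\dist_G(x,y)\le\Delta .
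\end{equation}

Given $\Delta$, we apply this transformation with $\eps=1$, identify each vertex with its first copy, and take $W=O(m)$ and a scale $D\in[4m,8m)$. Theorem~\ref{thm:NC} or Theorem~\ref{thm:logNC} provides a cover of $G'$ with weak diameter $\alpha'D$, where $\alpha'=O(\log^5n)$ or $\alpha'=O(\log n)$, respectively. By \eqref{eq:normalize}, its restriction to $V(G)$ is a weak $(\Delta,4\alpha'\Delta)$-neighborhood cover of $G$. This proves the second part of Theorem~\ref{thm:informed}.

For \APSP, we maintain such a cover for each $\Delta=2^j$ with $0\le j\le\lceil\log(nL)\rceil$. Given a query with $x\ne y$, say that $j$ \emph{passes} if $y\in\home(x)$ in the $j$th cover. This can be checked in time $O(\log n)$. If $j$ passes then $\dist_G(x,y)\le4\alpha'2^j$, and otherwise $\dist_G(x,y)>2^j$. If the largest index does not pass, we return $\infty$. Otherwise, binary search finds an index $j$ that passes, such that $j=0$ or $j-1$ does not pass. We return $4\alpha'2^j$, which is an $8\alpha'$-approximation. \qed

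\section{First Set of Tools: Procedure \proccut and Bumps}\label{sec:cut}

Until the end of Section~\ref{sec:together}, all splits are performed by the procedure described here. It is a variant of Procedure \proccut of \cite{Chu21}, which is based on ball growing \cite{LR99}. The difference is that we use exponential vertex weights.

\subsection{Procedure \proccut}

Fix a scale $D\ge1$, and let $R=20\lambda^2D$. The initial cluster has \emph{depth} $0$, and a cluster split off a cluster of depth $i$ has depth $i+1$. A new cluster will contain at most two thirds of the vertices of its parent, so all depths are at most $\lambda$. For a vertex $v$, let $n_v$ be the number of clusters of $\cset_D$ that contain it, and let
\[Y_v=\sum_{C\ni v}(\lambda-\operatorname{depth}(C)),\qquad w(v)=2^{n_v-1}(1+1/\lambda)^{Y_v}\ge1 .\]

The input to $\proccut(C,z)$ is a cluster $C$ and a vertex $z\in C$. Write $B(r)=B_{H_C}(z,r)$, and call a radius $r$ \emph{eligible} if $w(B(r+2D)\setminus B(r))\le w(B(r))/(10\lambda)$. For $r=0,2D,4D,\dots$, the procedure extends a run of Dijkstra's algorithm from $z$ until $B(r+2D)$ is known. If $|B(r+2D)|>2|C|/3$, it returns FAIL. Otherwise, if $r$ is eligible, it splits $C$ at $z$ with radius $r$ and terminates. A call that creates a cluster $C'$ takes time $\tO(|C'|)$, and a call that fails takes time $\tO(|C|)$.

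\begin{lemma}\label{lem:cut}
If $\proccut(C,z)$ fails, then $|B_{H_C}(z,R)|>2|C|/3$. Every vertex lies in at most $\lambda$ clusters of $\cset_D$ at any time, and is affected by at most $\omega$ splits at scale $D$.
\end{lemma}
\begin{proof}
Consider a split. For $v\in B(r)$, the value $n_v$ does not change and $Y_v$ drops by $1$, so $w(v)$ drops by $w(v)/(\lambda+1)$. For $v\in B(r+2D)\setminus B(r)$, the value $n_v$ grows by $1$ and $Y_v$ grows by at most $\lambda$, so $w(v)$ grows by at most $5w(v)$. Since $r$ is eligible, $w(V)$ does not increase. Hence $w(V)\le3W<2^\lambda$ always holds.

If all radii $0,2D,\dots,R-2D$ were ineligible, we would have $w(B(R))\ge(1+\frac1{10\lambda})^{10\lambda^2}\ge2^\lambda$. So the procedure stops with $r+2D\le R$, which proves the first assertion.

Since $2^{n_v-1}\le w(V)<2^\lambda$, we have $n_v\le\lambda$. Thus at most $\lambda-1$ splits increase $n_v$. Every other split that affects $v$ decreases $Y_v$. As $Y_v\geq 0$ starts at $\lambda$ and gains at most $\lambda(\lambda-1)$ in total, there are at most $\lambda^2$ such splits.
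\end{proof}

\subsection{Partitions of Unity and Bumps}

For each $C\in\cset_D$ we maintain a function $\psi_C:V\to[0,1]$ that vanishes outside $C$, such that $\sum_{C\in\cset_D}\psi_C\equiv1$. For $D<1$ these are the indicators of the singletons. For $D\ge1$ we start with $\psi_V\equiv1$. When $C$ is split at $z$ with radius $r$, we define, for $x\in C$,
\[\theta(x)=\min\Big\{1,\frac{(r+2D-\dist_{H_C}(z,x))^+}{2D}\Big\}.\]
We let $\psi_{C'}=\min\{\psi_C,\theta\}$, and replace $\psi_C$ by $(\psi_C-\theta)^+$. The sum of the functions is preserved, each of the two vanishes outside its cluster, and values change only at affected vertices.

\begin{claim}\label{claim:lip}
For every $C\in\cset_D$ and every edge $e$ of $G$, $|\nabla_e\psi_C|\le\omega/D$.
\end{claim}
\begin{proof}
This is trivial if $\ell(e)>D$. Otherwise, consider how a split of a cluster $C$ changes $\max_{S\in\cset_D}|\nabla_e\psi_S|$, which is initially $0$. If an endpoint of $e$ lies outside $C$, the maximum does not grow, because both new functions vanish there and are bounded by the old one at the other endpoint. If both endpoints lie in $C$, it grows by at most $|\nabla_e\theta|\le1/(2D)$, and only if an endpoint is affected. This happens at most $2\omega$ times.
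\end{proof}

\begin{definition}[Bumps]
Let $D\ge1$ be a scale. The \emph{$D$-bumps} are the non-zero functions of the following two kinds:
\begin{itemize}
\item $\frac d{2\omega}\psi_S\psi_{S'}$, where $d$ is a scale with $1/2\le d\le D/4$, $S\in\cset_d$, and $S'\in\cset_{2d}$; and
\item $\frac d{2\omega}\psi_S$, where $d=D/2$ and $S\in\cset_d$.
\end{itemize}
\end{definition}

By Claim~\ref{claim:lip}, every $D$-bump is Lipschitz, and its values lie in $[0,D]$. By Lemma~\ref{lem:cut}, a vertex lies in the supports of at most $\lambda^3$ such bumps, and the list of these bumps and of their values at the vertex changes at most $\lambda\omega$ times.

\begin{lemma}\label{lem:decomp}
Assume that all scales below $D$ are valid, and let $g:V\to[0,\alpha D]$ be Lipschitz. Then $g=\sum_\chi a_\chi\chi$, where $\chi$ ranges over $D$-bumps with $\supp\chi\subseteq\supp g$, and $|a_\chi|\le4\alpha\omega$.
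\end{lemma}
\begin{proof}
For a non-empty cluster $S$ let $g_S=\min_{x\in S}g(x)$, and let $g^{(d)}=\sum_{S\in\cset_d}g_S\psi_S$. Then $g^{(1/2)}=g$. Telescoping the differences $g^{(d)}-g^{(2d)}$ gives
\[g=\sum_{S\in\cset_{D/2}}g_S\psi_S+\sum_{1/2\le d\le D/4}\ \sum_{S\in\cset_d}\sum_{S'\in\cset_{2d}}(g_S-g_{S'})\psi_S\psi_{S'} .\]
In the first sum $g_S\le\alpha D=2\alpha d$, for $d=D/2$. In the second, if $x\in S\cap S'$, then both $g_S$ and $g_{S'}$ lie in $[g(x)-2\alpha d,g(x)]$. This gives the bound on $|a_\chi|$. If a coefficient is non-zero, then $g$ is positive on all of $S$ or on all of $S'$, and hence on the support of the bump.
\end{proof}

\section{Second Main Tool: Local Relaxation}\label{sec:relax}

Fix a scale $D\ge1$ and parameters $p\ge1$, $\Lambda\ge D$ and $0<\gamma\le1$. We are given a subgraph $H$ of $G$ with vertex set $C$. Each $x\in C$ has a \emph{source value} $s(x)\ge1$ and a \emph{sink value} $t(x)\ge0$. An \emph{update} deletes an edge or a vertex from $H$, increases a source value, or decreases a sink value. Let $\Phi^*$ be an upper bound on the initial number of edges of $H$ plus the sum, over all initial vertices $x$, of the largest value that $s(x)$ ever takes.

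For $y:C\to\mathbb R$ and an edge $e=(u,v)$ of $H$, we define
\begin{gather*}
\nu_e=\cosh(p\nabla_ey)\cdot\exp\Big(-p-\frac{y(u)+y(v)}{\Lambda}\Big),\qquad \mu(x)=s(x)+t(x)+\sum_{e\ni x}\nu_e,\\
\Phi(y)=\sum_{e\in E(H)}\nu_e+\sum_{x\in C}\Big(s(x)\exp\Big(-\frac{y(x)}\Lambda\Big)+t(x)\frac{y(x)^2}{\Lambda^2}\Big).
\end{gather*}
Intuitively, the sources push $y$ up, the sinks pull it down, and the edge terms keep it nearly Lipschitz. For a function $g$ on $V$, let $\partial_g\Phi=\sum_{x\in C}g(x)\cdot\partial\Phi/\partial y(x)$. We set $\gamma'=\gamma/(4\alpha\omega\lambda^3)$.

\begin{definition}[Stable Function]
A function $y:C\to[0,\Lambda]$ is \emph{stable} if $|\partial_\chi\Phi|\le\gamma'\mu(C\cap\supp\chi)$ for every $D$-bump $\chi$.
\end{definition}

\begin{theorem}\label{thm:relax}
There is a deterministic algorithm, \algrelax, that explicitly maintains $y:C\to[0,2\Lambda]$ with $\Phi(y)\le\Phi^*$, as the updates arrive and the bumps change. Whenever it is called, it either makes $y$ stable or returns a vertex $v$ with $y(v)>\Lambda$. Its total running time is $\tO(\Phi^*p^2/\gamma^2)$, plus $\tO(1)$ per update and per call.
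\end{theorem}
\begin{proof}
We start with $y\equiv0$, and let $\eta=\gamma'/(18p^2)$. A call repeats the following. If some vertex has $y(v)>\Lambda$, we return it. If $y$ is stable, we stop. Otherwise we take a bump $\chi$ that violates the definition, let $\sigma$ be the sign of $\partial_\chi\Phi$, and perform the \emph{step} $y\leftarrow(y-\sigma\eta\chi)^+$. Since $\chi\le\Lambda$, we always have $y\le2\Lambda$.

We first show that a step decreases $\Phi$. Let $A=C\cap\supp\chi$. Each $\nu_e$ is a sum of two exponentials of affine functions of $y$. When $y$ is replaced by $y-\sigma\eta\chi$, only the terms of $\Phi$ that involve a vertex of $A$ change, and every exponent changes by at most $\eta(p+2)\le3p\eta\le1$. We have $\exp(a)\le1+a+a^2$ for $|a|\le1$, and the second-order part of the sink term of $x$ is at most $t(x)\eta^2$. Therefore
\[\Phi(y-\sigma\eta\chi)\le\Phi(y)-\eta|\partial_\chi\Phi|+9p^2\eta^2\mu(A)\le\Phi(y)-\frac{\eta\gamma'}2\mu(A)\le\Phi(y)-\frac{\eta\gamma'}2|A| .\]
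Replacing a function by its positive part does not decrease its values, and does not increase their squares or their differences. So it does not increase any term of $\Phi$.

Since $y\ge0$, an increase in $s(x)$ raises $\Phi$ by at most the same amount. Other updates do not raise $\Phi$, and $\Phi$ does not depend on the bumps. Hence $0\le\Phi\le\Phi^*$ always holds, and the sum of $|A|$ over all steps is at most $2\Phi^*/(\eta\gamma')=\tO(\Phi^*p^2/\gamma^2)$.

It remains to implement a step in time $\tO(|A|)$. For each bump whose support meets $C$, we store the list of vertices in $C\cap\supp\chi$ and the two sums $\partial_\chi\Phi$ and $\mu(C\cap\supp\chi)$. We also keep lists of the violating bumps and of the vertices with $y(v)>\Lambda$. A change at $x$ alters $\mu$ and the partial derivatives of $\Phi$ only at $x$ and at its at most $3$ neighbors, and each of them contributes to at most $\lambda^3$ bumps. Updates are handled in the same way. The bumps at each vertex change $\tO(1)$ times, and the initial size of $C$ is at most $\Phi^*$, so these changes cost $\tO(\Phi^*)$ in total.
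\end{proof}

Since $\frac12\exp(p|\nabla_ey|-p-4)\le\nu_e\le\Phi^*$, the function $y$ always satisfies
\begin{equation}\label{eq:grad}
|\nabla_ey|\le1+(\ln\Phi^*+5)/p\qquad\text{for all }e\in E(H).
\end{equation}
The next lemma is the only consequence of stability that we need. Note that $\alpha$ does not appear in its conclusion.

\begin{lemma}\label{lem:stable}
Assume that $y$ is stable and that all scales below $D$ are valid. Let $g:V\to[0,\alpha D]$ be Lipschitz in $G$, and let $A=C\cap\supp g$. Then
\[\sum_{x\in C}\mu(x)g(x)\le3\Lambda\Big(\gamma\mu(A)+p\sum_{e\in E(H)}\nu_e\tanh(p\nabla_ey)\nabla_eg\Big)+7\sum_{x\in C}t(x)g(x).\]
\end{lemma}
\begin{proof}
Write $g=\sum a_\chi\chi$ as in Lemma~\ref{lem:decomp}. These bumps are supported inside $\supp g$, and each vertex lies in at most $\lambda^3$ supports. So $|\partial_g\Phi|\le4\alpha\omega\cdot\gamma'\lambda^3\mu(A)=\gamma\mu(A)$. On the other hand,
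\[\partial_g\Phi=p\sum_e\nu_e\tanh(p\nabla_ey)\nabla_eg-\frac1\Lambda\sum_{x\in C}\Big(\sum_{e\ni x}\nu_e+s(x)\exp\Big(-\frac{y(x)}\Lambda\Big)-2t(x)\frac{y(x)}\Lambda\Big)g(x).\]
As $y(x)\le\Lambda$, the expression in the outer parentheses is at least $(\mu(x)-7t(x))/3$. The lemma follows from $\partial_g\Phi\ge-\gamma\mu(A)$.
\end{proof}

\section{Third Main Tool: Online Routing with Edge Masses}\label{sec:route}

In this section we construct the matching player. Let $H$ be a subgraph of $G$ that initially has $N$ vertices, has edge lengths at most $R$, and undergoes edge and vertex deletions. We receive at most $T$ \emph{requests}, interleaved with the deletions. The $j$th request is a pair $X_j,X'_j$ of disjoint vertex sets of equal size. We call the sequence \emph{centered} if for every $j$ there is a vertex $z_j$ such that, for all $i\le j$, every vertex of $X_i\cup X_i'$ was within distance $3R$ of $z_j$ in $H$ at the time of the $i$th request.

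\begin{theorem}\label{thm:route}
There is a deterministic algorithm, \algroute, that, given $T$ and a centered sequence of at most $T$ requests, maintains a non-decreasing \emph{mass} $\pi_e\ge R$ on every edge. The total mass of all edges, including the deleted ones, is always at most $2\lambda RN$. The algorithm answers the $j$th request in time $\tO(NT^3)$ with a perfect matching between $X_j$ and $X_j'$, whose pairs can be connected by paths in the current graph $H$ so that each edge $e$ lies on at most $2\pi_e/\ell(e)$ of them.
\end{theorem}

It is important that the bound on the total mass does not depend on $T$. Its proof is a comparison argument of the kind used in online network design \cite{AAABN06} and in congestion balancing \cite{BGS20}.

\begin{proof}
Initially $\pi_e=R$ for all $e$, so the total mass is at most $1.5RN$. Let $\zeta(a)=\sqrt{a^2+T^{-2}}-1/T$. Then $\zeta(0)=0$, $\zeta(a)\ge(|a|-1/T)^+$, $|\zeta'|\le1$, and $0\le\zeta''\le T$.

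Consider the $j$th request. Let $b_j=\mathbf 1_{X_j}-\mathbf 1_{X_j'}$. We work in the connected component of $H$ that contains $X_j\cup X_j'$. For a function $\phi$ on its vertices, let
\[\pi_e(\phi)=\pi_e\exp(\zeta(\nabla_e\phi)),\qquad \Psi(\phi)=\langle b_j,\phi\rangle-\sum_e(\pi_e(\phi)-\pi_e),\qquad f_e=\frac{\pi_e(\phi)\zeta'(\nabla_e\phi)}{\ell(e)} .\]
The gradient $b'$ of $\Psi$ at $\phi$ equals $b_j$ minus the demand routed by $f$.

We start with $\phi\equiv0$ and iterate. In each iteration we apply Theorem~\ref{thm:trans} to $b'$, obtaining a flow $f'$ and a Lipschitz function $g$. If the cost of $f'$ exceeds $RN/T$, we set $\phi\leftarrow\phi+\eta g$, where $\eta=1/(24\lambda T^2)$, and continue. Otherwise we set $\pi_e\leftarrow\pi_e(\phi)+\ell(e)|f_e'|$ for all $e$, and return the matching that Theorem~\ref{thm:round} produces for $f+f'$. This flow routes $b_j$, and $\ell(e)\lceil|f_e+f_e'|\rceil\le\pi_e+\ell(e)\le2\pi_e$, as required.

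\begin{claim}\label{claim:mass}
Consider an iteration of the $j$th request. Assume that $\Psi\ge0$ holds now, and held at the end of every earlier request. Let $\Pi$ be the total mass, where the edges of the current component are counted with $\pi_e(\phi)$. Then $\Pi\le2\lambda RN$ and $\Psi(\phi)\le2\lambda RN$. The bound on $\Pi$ remains true after the final addition of the terms $\ell(e)|f'_e|$.
\end{claim}
\begin{proof}
Let $\phi_i$ be the final function of the $i$th request, for $i<j$, and let $\phi_j=\phi$. Since $\Psi\ge0$, the multiplicative changes of the $i$th request add mass at most $\langle b_i,\phi_i\rangle$, and this quantity is non-negative. The additive changes contribute at most $RN$ over all requests. Thus $\Pi\le2.5RN+\sum_{i\le j}\langle b_i,\phi_i\rangle$.

For each vertex $v$ that has appeared in a request, fix a path $P_v$ of length at most $3R$ from $v$ to $z_j$, in the graph $H$ at the time of the last such request. This path was also present at all earlier requests. The mass of an edge $e$ starts at $R$ and is now at most $\Pi$. Hence the sum of $|\nabla_e\phi_i|$, over the requests whose component contains $e$, is at most $\sum_i(\zeta(\nabla_e\phi_i)+1/T)\le\ln(\Pi/R)+1$. It follows that
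\[\sum_{i\le j}\langle b_i,\phi_i\rangle=\sum_{i\le j}\sum_vb_i(v)(\phi_i(v)-\phi_i(z_j))\le\sum_v\sum_{e\in P_v}\ell(e)\sum_{i:b_i(v)\ne0}|\nabla_e\phi_i|\le3RN(\ln(\Pi/R)+1).\]
So $a=\Pi/(RN)$ satisfies $a\le5.5+3\ln a+3\ln W$. Since $3\ln W\le1.22\lambda$ and $W$ is large, $a\le2\lambda$. Finally, $\Psi(\phi)\le\langle b_j,\phi\rangle\le3RN(\ln(2\lambda W)+1)\le2\lambda RN$.
\end{proof}

We now show by induction that every iteration increases $\Psi$, which starts at $0$. The second derivative of $a\mapsto\pi_e(\phi+ag)$ on $[0,1]$ is at most $\exp(1)(1+T)\pi_e(\phi)\le6T\pi_e(\phi)$. When we continue, $\langle b',g\rangle\ge RN/(2T)$. So by Claim~\ref{claim:mass},
\[\Psi(\phi+\eta g)\ge\Psi(\phi)+\frac{\eta RN}{2T}-3T\eta^2\cdot2\lambda RN=\Psi(\phi)+\frac{\eta RN}{4T}.\]
Therefore the claim always applies, and a request takes $O(\lambda^2T^3)$ iterations of time $\tO(N)$ each.
\end{proof}

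\section{Putting Everything Together: Proof of Theorem~\ref{thm:NC}}\label{sec:together}

At the initialization, and after each edge deletion, we process the scales in increasing order. Each cluster $C\in\cset_D$ is handled, from the moment of its creation, by its own copy of the algorithm below. We write $H=H_C$.

An \emph{event} at a vertex $x\in C$ is one of the following: an edge of $G$ incident to $x$ is deleted; $x$ is affected by a split at a scale below $D$; or $x$ is deleted from $C$. The algorithm for $C$ is notified of each such event. By Lemma~\ref{lem:cut}, there are at most $\lambda\omega+4$ events at $x$. We use the following parameters:
\begin{itemize}
\item $R=20\lambda^2D$, the largest radius explored by \proccut;
\item $D^*=D/\alpha$, the scale at which we record damage;
\item $\tau=1/(8\lambda\alpha^2)$, which controls how much damage a phase tolerates; and
\item $Q=4\lambda(\lambda\omega+4)/\tau=\tO(1)$, which bounds the number of phases.
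\end{itemize}

\subsection{The Algorithm for a Single Cluster}

\paragraph{Epochs.}
Let $N$ be the size of $C$ at the beginning of an epoch. The epoch ends, and the next one begins, as soon as $|C|<0.9N$. If $N$ is smaller than a sufficiently large constant, then at the beginning of the epoch and after each event we call \proccut on the vertices of $C$ until it fails for all of them. By Lemma~\ref{lem:cut}, any two balls of radius $R$ in $H$ then intersect, so $C$ has weak diameter at most $2R\le\alpha D$. We assume from now on that $N$ is large.

An epoch consists of phases, and each phase plays $O(\log W)$ Cut-Matching games, with at most $q^*=O(\log^3W)$ rounds in total. All phases of the epoch share one instance of \algroute on $H$, with $T=q^*(Q+1)$.

\paragraph{Starting a phase.}
We call $\proccut(C,z)$ on arbitrary vertices $z$ until a call fails (or the epoch ends). We call the vertex $z$ of the failed call the \emph{center} of the phase, and denote by $C_0$ and $H_0$ the cluster and its graph at this time. Let $K=B_{H_0}(z,R)$, with one vertex removed if its size is odd. By Lemma~\ref{lem:cut},
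\begin{equation}\label{eq:K}
|K|>2|C_0|/3-1\ge N/2\qquad\text{and}\qquad|C_0\setminus K|\le N/3+1 .
\end{equation}
We play $O(\log W)$ independent games on $K$, using Theorem~\ref{thm:cmg} as the cut player and \algroute as the matching player. The phase is \emph{successful} if at least one game is. No deletions occur during the games, and the random bits are fresh, so this happens with high probability whatever the adversary knows. The algorithm does not need to know which game succeeded; it only keeps the masses $\pi_e$, which do not change until the next phase.

The requests of an epoch form a centered sequence. Indeed, by \eqref{eq:K}, the set $K$ of any earlier phase intersects the current one. At the time of that earlier phase, each vertex of its set was within distance $2R$ of a common vertex. This common vertex was within distance $R$ of the current center, since distances in $H$ only grow.

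\paragraph{Damage, sources and sinks.}
A vertex of $C_0$ is \emph{touched} if an event has occurred at it since $C_0$ was defined. An edge of $H_0$ is \emph{dirty} if it has a touched endpoint. Let $K'$ be the set of untouched vertices of $K$.

For each cluster $S$ of $\cset_{D^*}$, let $S_0$ be its intersection with $C_0$ at the time when $C_0$ was defined. Let $U_S$ be the set of untouched vertices of $S_0$, and let $\dam(S)$ be the total mass of the dirty edges incident to $S_0$. For $x\in U_S$, we let $\beta_S(x)$ be the ratio $\dam(S)/|U_S|$, rounded up to an integral power of $2$ if it is non-zero. When $x$ is touched, $\beta_S(x)$ keeps its last value. These values never decrease. We write $\pi(x)$ for the total mass of the edges of $H_0$ incident to $x$, and set
\[s(x)=1+\frac{\pi(x)+4\alpha^2\sum_{S:x\in S_0}\beta_S(x)}{2\lambda R},\qquad t(x)=\begin{cases}200&x\in K',\\0&\text{otherwise.}\end{cases}\]

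\paragraph{Running a phase.}
We initialize \algrelax on $H$ with these values and with $p=\lambda$, $\Lambda=4R$ and $\gamma=1$. Immediately afterwards, and whenever new events have occurred, we do the following.
\begin{enumerate}
\item If the total mass of the dirty edges exceeds $\tau RN$, end the phase and start a new one.
\item Otherwise, update $H$, $s$ and $t$, and call \algrelax. If $y$ becomes stable, stop.
\item If \algrelax returns a vertex $v$, call $\proccut(C,v)$, and go back to Step 1, unless the epoch has ended.
\end{enumerate}

\subsection{Running Time}

\begin{claim}\label{claim:sources}
Throughout a phase, $\sum_{x\in C_0}s(x)\le4N$. Consequently, we may take $\Phi^*=6N$, and $\mu(C)\le216N$ always holds.
\end{claim}
\begin{proof}
By Theorem~\ref{thm:route}, $\sum_x\pi(x)\le4\lambda RN$. Fix $S$, and order the vertices of $S_0$ from the last one touched to the first, with the untouched ones in front. When $\beta_S$ was last set at the $i$th vertex, we had $|U_S|\ge i$. So $\sum_x\beta_S(x)\le2\dam(S)(1+\ln W)\le2\lambda\dam(S)$. Each edge is incident to at most $2\lambda$ sets $S_0$, so $\sum_S\dam(S)\le2\lambda\tau RN$ whenever Step 2 is executed. Altogether,
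\[\sum_{x\in C_0}s(x)\le N+\frac{4\lambda RN+16\alpha^2\lambda^2\tau RN}{2\lambda R}=4N .\]
As $H_0$ has at most $1.5N$ edges, $\Phi^*=6N$ is a valid bound, and $\mu(C)\le4N+200N+2\Phi^*$.
\end{proof}

\begin{claim}\label{claim:nofail}
The call to \proccut in Step 3 does not fail.
\end{claim}
\begin{proof}
By \eqref{eq:grad}, $|\nabla_ey|\le2$ on $H$. Since $y(v)>\Lambda=4R$, we have $y>\Lambda/2$ on $B_H(v,R)$. Each vertex of $K'$ in this ball contributes at least $50$ to $\Phi\le6N$, so there are at most $0.12N$ such vertices. Every vertex of $K\setminus K'$ is incident to a dirty edge, whose mass is at least $R$, so $|K\setminus K'|\le2\tau N$. Together with \eqref{eq:K}, we get
\[|B_H(v,R)|\le0.12N+2\tau N+N/3+1\le0.6N\le2|C|/3 .\]
The claim now follows from Lemma~\ref{lem:cut}.
\end{proof}

\begin{claim}\label{claim:phases}
An epoch has at most $Q+1$ phases. In particular, \algroute receives at most $T$ requests.
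\end{claim}
\begin{proof}
Suppose that $Q+1$ phases have ended in Step 1. They made at most $T$ requests, so the total mass is at most $2\lambda RN$. An edge is dirty in a phase only if an event occurs at one of its endpoints during that phase, so it is dirty in at most $2(\lambda\omega+4)$ phases. Masses never decrease. Hence the dirty masses of these phases sum to at most $2(\lambda\omega+4)\cdot2\lambda RN=Q\tau RN$. But each of them exceeds $\tau RN$, a contradiction.
\end{proof}

We now bound the time of one phase, apart from the successful calls to \proccut. The failed call and the games take time $\tO(N)$, since $T=\tO(1)$. The ratio $\dam(S)/|U_S|$ is non-decreasing, and lies between $R/N$ and $RN$ when it is non-zero. So each $\beta_S(x)$ changes $O(\log W)$ times, and there are $\tO(N)$ updates in all. Each execution of Step 3 deletes a vertex from $C$, by Claim~\ref{claim:nofail}, so there are also $\tO(N)$ calls to \algrelax. By Theorem~\ref{thm:relax}, the phase takes time $\tO(N)$.

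By Claim~\ref{claim:phases}, an epoch also takes time $\tO(N)$, and $N$ decreases geometrically between epochs. We charge each successful call to \proccut to the cluster it creates. The time spent on a cluster is then near-linear in its initial size. By Lemma~\ref{lem:cut}, these sizes sum to at most $(\omega+1)|V|$ at each scale. The total update time is therefore $\tO(|V|)$, regardless of the random choices.

\subsection{Bounding the Diameter}

With high probability all phases of all clusters are successful, and we assume that this is the case. Fix a time at which the initialization or an update has been completed. We prove that all scales are valid by induction on $D$. Scales below $1$ are trivially valid. Assume that all scales below $D$ are valid, and consider a cluster $C\in\cset_D$, whose function $y$ is now stable.

For a Lipschitz function $g:V\to[0,\alpha D]$, we denote
\[A=C\cap\supp g\qquad\text{and}\qquad A^+=C\cap B_G(A,D).\]
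The following lemma shows that the expander embedded at the start of the phase is still useful, provided that we pay for the damage near $A$.

\begin{lemma}\label{lem:poincare}
If $|A\cap K|\le|K|/2$, then $\sum_{x\in K'}g(x)\le4c_0\lambda^2R\cdot s(A^+)$.
\end{lemma}
\begin{proof}
Let $\hat g$ agree with $g$ on the untouched vertices of $C_0$, and vanish on the touched ones. Untouched vertices lie in $C$, so $\supp\hat g\subseteq A$. Take a successful game, apply its expansion guarantee to the sets $\{x\in K:\hat g(x)>a\}$, and integrate over $a\ge0$. By averaging over the rounds, the game has a matching $M$ with
\begin{equation}\label{eq:coarea}
\sum_{x\in K'}g(x)\le c_0\lambda\sum_{(u,v)\in M}|\hat g(u)-\hat g(v)| .
\end{equation}
The pairs of $M$ are connected by paths in $H_0$, with each edge $e$ lying on at most $2\pi_e/\ell(e)$ of them. Let $F$ be the set of dirty edges that have an endpoint within distance $D^*$, in $H_0$, of an untouched vertex of $A$.

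Consider a pair $(u,v)\in M$ with $\hat g(u)>\hat g(v)$; note that $u$ is untouched. Direct its path from $u$ to $v$, and cut it into segments at all untouched vertices. A segment $P$ starts at an untouched vertex $x$, and ends at a vertex $x'$ that is either untouched or equal to $v$. The difference $\hat g(u)-\hat g(v)$ is the sum of the \emph{drops} $\hat g(x)-\hat g(x')$ of the segments. A drop can be positive only if $x\in A$, so we consider only such segments. Either $P$ is a single edge that is not dirty, or all its edges are dirty. We distinguish four cases.
\begin{enumerate}
\item $P$ is a single edge $e$ that is not dirty. Then $e$ is still present in $G$ and is incident to $A$. The drop is at most $\ell(e)$.
\item $P$ is dirty and $\ell(P)>D^*$. The shortest prefix of $P$ of length more than $D^*$ consists of edges of $F$. The drop is at most $\alpha D=\alpha^2D^*\le\alpha^2\ell(P\cap F)$.
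\item $P$ is dirty, $\ell(P)\le D^*$, and $x'$ is untouched. Then $P\subseteq F$. Let $d\le D^*$ be the smallest scale with $d\ge\ell(P)$. When $C_0$ was defined, $x$ and $x'$ lay in a common cluster of $\cset_d$, by Observation~\ref{obs:cover}. Neither was affected by a split at scale $d$ since then, so they still do. The drop is at most $\dist_G(x,x')\le\alpha d\le2\alpha\ell(P)\le\alpha^2\ell(P\cap F)$.
\item $P$ is dirty, $\ell(P)\le D^*$, and $x'=v$ is touched. Then $v$ is an endpoint of an edge of $F$, and the drop is at most $\alpha D$. Since $M$ is a matching, this case occurs at most $2|F|\le2\pi(F)/R$ times over all pairs.
\end{enumerate}
Summing over all pairs, we obtain
\begin{equation}\label{eq:drops}
\sum_{(u,v)\in M}|\hat g(u)-\hat g(v)|\le2\sum_{x\in A}\pi(x)+2\alpha^2\pi(F)+2\alpha\pi(F)\le2\sum_{x\in A}\pi(x)+4\alpha^2\pi(F).
\end{equation}

It remains to bound $\pi(F)$. By Observation~\ref{obs:cover}, for each untouched $x\in A$, the ball $B_{H_0}(x,D^*)$ is contained in some set $S_0$, and then $x\in U_S$. So $\pi(F)$ is at most the sum of $\dam(S)$ over all $S$ with $U_S\cap A\ne\emptyset$. The vertices of $U_S$ still lie in $S$, whose weak diameter is at most $\alpha D^*=D$. Hence $U_S\subseteq A^+$ for each such $S$. Since $\dam(S)\le\sum_{x\in U_S}\beta_S(x)$, we conclude that $\pi(F)\le\sum_{x\in A^+}\sum_S\beta_S(x)$. By the definition of $s$, the right-hand side of \eqref{eq:drops} is at most $4\lambda R\cdot s(A^+)$. The lemma now follows from \eqref{eq:coarea}.
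\end{proof}

We combine this lemma with Lemma~\ref{lem:stable}. Only edges incident to $A$ have $\nabla_eg\ne0$, so the sum over edges in Lemma~\ref{lem:stable} is at most $\mu(A)$. Let $\rho=12000c_0\lambda^2R$. If $|A\cap K|\le|K|/2$, then
\begin{equation}\label{eq:growth}
\sum_{x\in C}\mu(x)g(x)\le12R(1+\lambda)\mu(A)+1400\sum_{x\in K'}g(x)\le\frac\rho2\cdot\mu(A^+).
\end{equation}

Fix $v\in C$, and write $C(r)=C\cap B_G(v,r)$ and $r^*=\lambda(\rho+D)$. We claim that $C(r^*)$ contains more than half of the vertices of $K$. Assume otherwise. For $0\le r\le r^*-\rho-D$, consider
\[g(x)=\min\{\rho,(r+\rho-\dist_G(v,x))^+\}.\]
This function is Lipschitz, is bounded by $\rho\le\alpha D$, and equals $\rho$ on $C(r)$. Moreover, $A\subseteq C(r^*)$ and $A^+\subseteq C(r+\rho+D)$. So \eqref{eq:growth} gives $\mu(C(r+\rho+D))\ge2\mu(C(r))$. Since $\mu(v)\ge1$, we get $\mu(C(r^*))\ge2^\lambda>216W$, contradicting Claim~\ref{claim:sources}.

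It follows that the balls of radius $r^*$ around any two vertices of $C$ intersect. The weak diameter of $C$ is thus at most $2r^*=2\lambda(240000c_0\lambda^4+1)D\le\alpha D$. This completes the induction, and the proof of Theorem~\ref{thm:NC}.

Randomness was used only in Theorem~\ref{thm:cmg}. The quality of the cut player enters only through $q^*$ and through the factor $c_0\lambda$ in \eqref{eq:coarea}. Any other polylogarithmic bounds would do, with a correspondingly larger polylogarithmic $\alpha$.

\section{Logarithmic Approximation: Proof of Theorem~\ref{thm:logNC}}\label{sec:log}

We first show how to maintain accurate distances to a fixed vertex set. We then describe an ideal algorithm, ignoring its running time, and finally simulate it efficiently.

\subsection{Distances to a Fixed Set}

\begin{lemma}\label{lem:sssp}
Let $H$ be an $N$-vertex subgraph of $G$ that undergoes edge and vertex deletions, and let $Z\subseteq V(H)$, $\Delta>0$ and $1/W\le\eps\le1/4$. In total time $\tO(N\poly(1/\eps))$, we can explicitly maintain for every vertex $v$ an estimate of $\min\{\Delta,\dist_H(v,Z)\}$. With high probability, all estimates always have additive error at most $33\eps\Delta$.
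\end{lemma}
\begin{proof}
We implement a vertex deletion by deleting the edges of $H$ at that vertex. Add a root $z$, with permanent edges of length $0$ to the vertices of $Z$, and of length $\Delta$ to all other vertices. The desired quantity is now the distance from $z$. Apply the transformation of Section~\ref{sec:valid} with parameters $\Delta$ and $\eps$, and let $z$ also denote one copy of the root. We obtain a valid input $(G',W^3)$ with $n'=O(N)$ vertices.

Let $d(x)=\dist_{G'}(z,x)$. By \eqref{eq:normalize}, $d(x)\le2\Delta/\delta$ at all times. Choose a scale $D\in[8\Delta/\delta,16\Delta/\delta)$, and let $\Lambda=D$, so that $d\le\Lambda/4$. It suffices to maintain $d$ with additive error $2\eps\Lambda$, as the final error is then at most $2\eps\Lambda\delta+\eps\Delta\le33\eps\Delta$.

We run the algorithm of Theorem~\ref{thm:NC} on $G'$. Using its bumps, we run \algrelax on the entire graph $G'$, calling it after every update. We set $s\equiv1$, so that $\Phi^*=3n'$. We set $t(z)=3n'/\eps^2$, and $t=0$ elsewhere. Finally, we let $\gamma=\eps/(24\lceil\log(8n')\rceil)$, and choose $p=O(\eps^{-1}\log W)$ such that $(\ln\Phi^*+5)/p\le\eps$ and $3p\exp(-\eps p)\le\gamma$. Our estimate of $d$ is $y$.

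Since $\Phi\le\Phi^*$, we have $y(z)\le\eps\Lambda$. By \eqref{eq:grad}, $|\nabla_ey|\le1+\eps$ for all $e$. So $y\le\eps\Lambda+(1+\eps)d\le d+2\eps\Lambda<\Lambda$. In particular, every call makes $y$ stable.

For the lower bound, let $h=(1-\eps)d-y$. For $a\ge0$, let $A_a=\{x:h(x)>a\}$ and $g=\frac12(h-a)^+$. Then $g$ is Lipschitz, $g\le\Lambda$, $\supp g=A_a$, and $g(z)=0$. Consider the edge terms in Lemma~\ref{lem:stable}. If $|\nabla_ey|\ge1-\eps$, then $\nabla_ey\cdot\nabla_eh\le0$, and so the term of $e$ is not positive. Every other edge has $\nu_e\le\exp(-\eps p)$, and at most $3|A_a|$ edges have $\nabla_eg\ne0$. So $p$ times the sum over the edges is at most $\gamma|A_a|\le\gamma\mu(A_a)$. Lemma~\ref{lem:stable} now gives
\[\sum_x\mu(x)(h(x)-a)^+\le12\gamma\Lambda\cdot\mu(A_a),\qquad\text{and hence}\qquad\mu(A_{a+24\gamma\Lambda})\le\mu(A_a)/2 .\]
As $z\notin A_0$, we have $\mu(A_0)\le n'+2\Phi^*=7n'$. By the choice of $\gamma$, it follows that $\mu(A_{\eps\Lambda})<1$, so this set is empty. Therefore $y\ge(1-\eps)d-\eps\Lambda\ge d-2\eps\Lambda$.
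\end{proof}

\subsection{The Ideal Algorithm}

We return to the valid input $(G,W)$ and the scale $D$ of Theorem~\ref{thm:logNC}. Let $k=\lceil\log W/\log\log W\rceil$, and let $\xi=D/(c\log W)$ for a large constant $c$. Consider a cluster $C$, let $H=H_C$, and let $N$ be the size of $C$ when it was created. Let $\sigma_i=(3/4)^iN$, and let $I$ be the least index $i\ge1$ with $\sigma_i\le1$. We set
\[a_i=\lceil k/i\rceil,\qquad\theta_i=\sum_{j=i}^{I-1}(2a_j+2)D,\qquad\Delta=\theta_1+D .\]
Since $I=O(\log W)$, we have $\Delta=O(D(I+k\log I))=O(D\log W)$.

Let $\kappa_i$ be the continuous function that equals $1$ on $[0,\sigma_{i+1}]$, equals $0$ on $[\sigma_i,\infty)$, and is linear in between. For $v\in C$ and $1\le i\le I$, define
\[F_i(v)=\int_0^\Delta\kappa_i(|B_H(v,r)|)\,dr .\]
This is a smoothed version of the radius at which the ball around $v$ reaches size $\sigma_i$. It can be computed exactly in time $\tO(1+\sigma_i)$ by Dijkstra's algorithm, and $F_I(v)=0$. The integrand is non-increasing, so for $0\le r\le\Delta$,
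\begin{equation}\label{eq:F}
r>F_i(v)\ \Longrightarrow\ |B_H(v,r)|>\sigma_{i+1},\qquad\qquad r<F_i(v)\ \Longrightarrow\ |B_H(v,r)|<\sigma_i .
\end{equation}

The \emph{options} of $C$ are STOP, which has \emph{score} $0$, and the pairs $(v,i)$ with $v\in C$ and $1\le i<I$, which have score $F_i(v)-\theta_i$. An option of score $h$ has \emph{weight} $2^{\lfloor h/\xi\rfloor}$. A \emph{draw} selects an option with probability proportional to its weight.

When $C$ is created, and after each deletion of an edge from $H$, the ideal algorithm performs draws until it selects STOP. If it selects $(v,i)$, it checks that
\begin{equation}\label{eq:gap}
F_i(v)-F_{i+1}(v)>(2a_i+1)D,
\end{equation}
and aborts if this is false. Otherwise, let $r_0=F_{i+1}(v)+D$. By \eqref{eq:F}, we have $|B_H(v,r_0)|>\sigma_{i+2}$ and $|B_H(v,r_0+2a_iD)|<\sigma_i$. So some $r=r_0+2jD$ with $0\le j<a_i$ satisfies
\begin{equation}\label{eq:layer}
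|B_H(v,r+2D)|\le(4/3)^{2/a_i}|B_H(v,r)|\le(4/3)^{2i/k}|B_H(v,r)| .
\end{equation}
The algorithm splits $C$ at $v$ with the smallest such radius $r$. The size of the new cluster lies between $\sigma_{i+2}$ and $\sigma_i$.

\begin{claim}\label{claim:size}
The initial sizes of all clusters sum to $O(|V|\log^3W)$.
\end{claim}
\begin{proof}
Let $N'$ be the size of the new cluster in the split above. By \eqref{eq:layer}, and since $N'<(3/4)^iN$, we have $(N')^{1+2/k}\le|B_H(v,r)|\cdot N^{2/k}$. The vertices of $B_H(v,r)$ are deleted from $C$. So the sum of $(N')^{1+2/k}$ over all clusters split off $C$ is at most $N^{1+2/k}$. By induction, the initial sizes of the clusters of any one depth sum to at most $|V|^{1+2/k}\le|V|\log^2W$. There are $O(\log W)$ depths, since $N'<3N/4$.
\end{proof}

\begin{claim}\label{claim:ideal}
With high probability, the ideal algorithm never aborts, and whenever it selects STOP for $C$, the graph $H$ has diameter at most $2\Delta$.
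\end{claim}
\begin{proof}
By Claim~\ref{claim:size}, there are $\poly(W)$ draws, each with $\poly(W)$ options. If the score of an option is at least $D$ below the maximum score, then it is selected with probability at most $2^{1-D/\xi}=2W^{-c}$. So with high probability no such option is ever selected.

In this case, if $(v,i)$ is selected, then $F_i(v)-\theta_i>F_{i+1}(v)-\theta_{i+1}-D$, where for $i+1=I$ we compare with STOP. This is \eqref{eq:gap}. If STOP is selected, then $F_1(v)<\theta_1+D=\Delta$ for all $v\in C$. By \eqref{eq:F}, $|B_H(v,\Delta)|>\sigma_2>N/2$, so any two such balls intersect.
\end{proof}

\subsection{Simulating the Draws}

\paragraph{Estimating the scores.}
Let $\eps=\xi/(49\Delta)=\Omega(1/\log^2W)$. When $C$ is created, for each $1\le i<I$, we choose $O(\eps^{-2}\log W)$ independent random subsets of $C$. Each of them contains each vertex independently with probability $1/(2\sigma_i)$. We run the algorithm of Lemma~\ref{lem:sssp} on $H$ for each of these sets.

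A random set misses $a$ given vertices with probability $P_i(a)=(1-\frac1{2\sigma_i})^a$. On $[0,\sigma_i]$ we have $|P_i'|\ge1/(4\sigma_i)$, while the slope of $\kappa_i$ is at most $4/\sigma_i$ in absolute value. So $\kappa_i=\hat\kappa_i\circ P_i$ for a non-decreasing function $\hat\kappa_i:[0,1]\to[0,1]$ of slope at most $16$. Let $\hat P_{i,v}(r)$ be the fraction of the sets of index $i$ whose estimated distance from $v$ exceeds $r$. We maintain
\[\hat F_i(v)=\int_0^\Delta\hat\kappa_i(\hat P_{i,v}(r))\,dr,\]
recomputing it in time $\tO(1)$ whenever one of the distance estimates of $v$ changes. This takes total time $\tO(N)$ for the cluster.

\begin{observation}\label{obs:est}
If the sequence of graphs $H$ is independent of the random sets, then with high probability $|\hat F_i(v)-F_i(v)|\le\xi$ holds for all $v$ and $i$ at all times.
\end{observation}
\begin{proof}
There are $\poly(W)$ different balls over all times. By Hoeffding's inequality, with high probability, for every ball $B$ and index $i$, the fraction of the sets of index $i$ that miss $B$ is within $\eps$ of $P_i(|B|)$. With exact distances, the error of $\hat F_i(v)$ would thus be at most $16\eps\Delta$. The integrand is a non-increasing function of $r$ with values in $[0,1]$, and changing every distance by at most $33\eps\Delta$ shifts it by at most this amount. So the total error is at most $49\eps\Delta=\xi$.
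\end{proof}

\paragraph{Rejection sampling.}
The \emph{proposal weight} of $(v,i)$ is $2^{\lfloor(\hat F_i(v)-\theta_i)/\xi\rfloor+1}$, and that of STOP is $1$. We keep these numbers, which have $O(\log^2W)$ bits, in a balanced tree of partial sums. To simulate a draw, we \emph{propose} an option with probability proportional to its proposal weight, and compute its true weight exactly. We accept it with probability equal to the true weight divided by the proposal weight, and abort if this ratio is not in $[1/4,1]$. We repeat this until an option is accepted.

We call the estimates \emph{accurate} if they satisfy the bound of Observation~\ref{obs:est}. In this case the ratio lies in $[1/4,1]$ for every option. The accepted option then has exactly the distribution of an ideal draw, whatever the values of the estimates are.

\paragraph{Correctness against an adaptive adversary.}
Fix an adversary, and consider two experiments. In the first, the adversary interacts with the ideal algorithm, and we maintain the estimates on the side without using them. The sequence of deletions and splits is then independent of the random sets. By Observation~\ref{obs:est}, with high probability the estimates are accurate at every draw. In the second experiment, the adversary interacts with the simulation.

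Consider the joint history of the deletions, the outcomes of the draws, and the states of the estimating data structures. Rejected proposals are not part of this history: the adversary does not see them, and they do not change the data structures. Given any history for which the estimates are accurate, the next outcome has the same distribution in both experiments. By induction, the two histories have the same distribution up to the first draw with inaccurate estimates. Such a draw is therefore equally unlikely in the second experiment, and Claims~\ref{claim:size} and~\ref{claim:ideal} hold for the simulation with high probability. In particular, after each update every graph $H_C$ has diameter $O(D\log W)$.

\paragraph{Running time.}
A proposal of STOP is always accepted, and takes time $\tO(1)$. A proposal $(v,i)$ takes time $\tO(\sigma_i)$, including the split if it is accepted. It is accepted with probability at least $1/4$, conditioned on the past. So with high probability, for every cluster and every index $i$, each run of consecutive rejections among the proposals of index $i$ has length $O(\log W)$. An accepted proposal of index $i$ creates a cluster of size more than $\sigma_{i+2}>\sigma_i/2$, to which we charge it and the run preceding it. The final run of each index is charged to $C$ itself. Thus every cluster is charged time near-linear in its initial size. By Claim~\ref{claim:size}, the total update time is $\tO(|V|)$. This completes the proof of Theorem~\ref{thm:logNC}, and hence of Theorem~\ref{thm:main}.

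\end{document}
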